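\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{rema}{Remark}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{Degrees of curves on hypersurfaces defined over the rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Let $X\subset \PP^{n+1}$ be a smooth complex hypersurface of degree $d$ and dimension $n\geq 3$. Its general plane sections are curves of degree $d$. Can one choose $X$, with an equation having rational coefficients, so that $d$ divides the degree of every curve on $X$?

Griffiths and Harris conjectured that this divisibility holds on a very general complex hypersurface when $n=3$ and $d\geq 6$ \cite{GH}. Paulsen extended the conjecture to all $n$ and $d\geq 2n$ \cite{paulsen}. The question above asks for more. One example implies the conjecture for the given $n$ and $d$, whereas a statement about very general hypersurfaces need not apply to a single one defined over a number field. Moreover, the threefolds for which the divisibility fails are dense in the parameter space (\cite{SV}, Remark 1).

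The first divisibility results are due to Koll\'ar and van Geemen \cite{trento}, with an improvement by Debarre, Hulek and Spandaw \cite{DHS}. They give proper divisors of $d$. Following an idea of Hassett and Tschinkel, Totaro obtained such results over $\QQ$ by reduction modulo a prime \cite{totaro}. Paulsen \cite{paulsen} proved the conjecture when $d$ is prime to $n!$ and the prime powers dividing $d$ are at most of the order of $d^{1/n}$. For $n=3$ these degrees have density about $1.6\%$. He also gave a threefold over $\QQ$ with the required property, of degree $53599$, and noted that other degrees can be treated in the same way.

We show that the answer is yes, in every dimension, for almost all $d$ prime to $n!$. More precisely, there is a constant $c=c(n)$ such that it is enough to assume that $d$ is prime to $n!$ and that no prime power dividing $d$ exceeds $d/c$ (Theorem \ref{thQ}). The second condition excludes only $O(x/\log x)$ integers $d\leq x$. For $n=3$ the degrees so obtained have density $1/3$. If we drop the first condition, the same conclusion holds up to a factor depending only on $n$, which divides $72$ when $n=3$. The examples are given by congruences on the coefficients, so they form a positive proportion of all hypersurfaces over $\QQ$ of their degree. The method does not reach prime degrees, nor does it remove the bounded factor at the primes $\leq n$.

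The main new ingredient is an identity on a blow-up of $\PP^n$, which writes the hyperplane class as a rational combination of base point free pencils (Theorem \ref{thpencils}). With it we construct, over finite fields, hypersurfaces of any sufficiently large degree $d=q\mu$ on which the degrees of curves are essentially divisible by $q$, where ``sufficiently large'' is a bound on $\mu$ alone (Theorem \ref{thfinite}). In the last section we compute, for our examples, the defect of the integral Hodge and Tate conjectures (Theorem \ref{thhodge}).

\section{On the examples of Koll\'ar and Totaro}\label{sec1}

For $n\geq 1$ we put
$$
a_n=\prod_{p\ {\rm prime}}p^{\lfloor (n-1)/(p-1)\rfloor},\qquad b_n=n!\,a_n .
$$
Thus $a_1=1$, $a_2=2$, $a_3=12$ and $b_3=72$. The prime factors of $b_n$ are the primes $\leq n$.

Let $q$ be a positive integer and $F$ a non-zero form in $n+2$ variables over a field $k$. We consider the following property of $F$:

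\medskip

\noindent $(D_q)$ \ {\it For every integral curve $C\subset\PP^{n+1}_{\overline k}$ on which $F$ vanishes, $q$ divides $b_n\deg C$.}

\medskip

\noindent The hypersurface $F=0$ may be singular, reducible or non-reduced. A product of forms satisfying $(D_q)$ satisfies $(D_q)$, since one of the factors vanishes on $C$. This use of products is due to Paulsen \cite{paulsen}.

The next lemma is Koll\'ar's specialization argument (\cite{trento}; see also \cite{SV}, Section 2), in the mixed characteristic form used in \cite{totaro}.

\begin{lemm}\label{lemspec}
Let $F$ be a form in $n+2$ variables with integral coefficients. Assume that its reduction modulo a prime $\ell$ is non-zero and satisfies $(D_q)$. Then $q$ divides $b_n\deg Z$ for every subvariety $Z\subset\PP^{n+1}_\CC$ of positive dimension on which $F$ vanishes.
\end{lemm}

\noindent {\bf Proof.} Cutting by general hyperplanes, we may assume that $Z$ is a curve. Let $\mathcal X\subset\PP^{n+1}_\ZZ$ be the subscheme $F=0$. The Hilbert scheme of subschemes of $\mathcal X$ having the Hilbert polynomial of $Z$ is projective over $\ZZ$ (\cite{kollarbook}, I.1.4). It has a complex point, so its image in ${\rm Spec}\,\ZZ$ is closed and contains the generic point. Hence it has a point over $\overline\FF_\ell$. This point is a one-dimensional subscheme of $\mathcal X_{\overline\FF_\ell}$ whose cycle has degree $\deg Z$, and $(D_q)$ applies to each component of that cycle.
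\cqfd

To obtain such forms, Koll\'ar takes a polarized $n$-fold $(Y,L)$ on which all curves have degree divisible by $q$, and maps it onto a hypersurface of degree $L^n$. What matters is the ratio $L^n/q$. For $(\PP^n,\OO(q))$ it is $q^{n-1}$, which is too large when $q$ is close to $d$. For the abelian varieties with a polarization of type $(1,\ldots,1,q)$ used in \cite{trento}, \cite{DHS} and \cite{totaro}, it is $n!$. This is independent of $q$, but products of these forms only have degrees divisible by $n!$. We shall look for ratios which are independent of $q$ and have no common factor.

\section{An identity between pencils}\label{sec2}

In this section the ground field is $\overline\QQ$. By a {\it model} of $\PP^n$ we mean a normal projective variety $R$ with a birational morphism to $\PP^n$. We write $H\in\Pic(R)$ for the pull-back of $\OO(1)$, so that $H^n=1$. Finitely many rational maps from $\PP^n$ to projective varieties always become morphisms on some model, namely the normalization of the closure of their joint graph.

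On the blow-up of $\PP^2$ at four general points there are four pencils of lines and one pencil of conics. The sum of the first four classes minus the fifth is $2H$. This classical relation generalizes as follows.

\begin{theo}\label{thpencils}
For every $n\geq1$ there exist a model $R$ of $\PP^n$, morphisms $f_1,\ldots,f_s:R\to\PP^1$ and integers $\lambda_1,\ldots,\lambda_s$ such that, with $e_i=f_i^*\OO(1)$,
\begin{equation}\label{identity}
a_nH=\sum_{i=1}^s\lambda_ie_i\quad\hbox{in }\Pic(R).
\end{equation}
One can moreover arrange that $H+t(e_1+\cdots+e_s)$ is ample for all integers $t\geq1$.
\end{theo}

\noindent {\bf Proof.} We prove (\ref{identity}) by induction, the case $n=1$ being clear. Let $n\geq2$, and let $k\geq2$ be an integer. The $n$ hypersurfaces $x_j^k=x_0^k$, $1\leq j\leq n$, meet transversally in a set $T$ of $k^n$ points of $\PP^n$. Blow up $T$, and let $D_z$ be the exceptional divisor over $z\in T$. The projections $p_z$ from the points $z\in T$, and the map
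$$
\psi=(x_1^k-x_0^k:\cdots:x_n^k-x_0^k),
$$
become morphisms to $\PP^{n-1}$. They are all dominant, $\psi$ being the $k$-th power map followed by a linear projection. We have $p_z^*\OO(1)=H-D_z$ and $\psi^*\OO(1)=kH-\sum_zD_z$, whence
\begin{equation}\label{step}
(k^n-k)H=\sum_{z\in T}p_z^*\OO(1)-\psi^*\OO(1).
\end{equation}

Let $R_{n-1}$ be a model of $\PP^{n-1}$ given by the induction hypothesis. On a suitable model of $\PP^n$ dominating the blow-up, the maps $p_z$ and $\psi$ lift to morphisms to $R_{n-1}$. Multiply (\ref{step}) by $a_{n-1}$ and pull back the identity on $R_{n-1}$. We find that $a_{n-1}(k^n-k)H$ is an integral combination of classes $f^*\OO(1)$, where the $f$ are morphisms to $\PP^1$.

A prime $p$ divides $k^n-k$ for all $k$ if and only if $p-1$ divides $n-1$, and $p^2$ does not divide $p^n-p$. Therefore
$$
\gcd_{k\geq2}\,(k^n-k)=\prod_{p-1\,\mid\, n-1}p=a_n/a_{n-1}.
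$$
This gcd is attained by finitely many values of $k$. Combining the corresponding relations on a common model $R'$, we obtain (\ref{identity}) on $R'$.

Finally, let $R$ be the normalization of the image of $R'$ in $\PP^n\times(\PP^1)^s$. It is a model of $\PP^n$ on which the $f_i$ are morphisms. The morphism $R'\to R$ is birational and $R$ is normal, so $\Pic(R)\to\Pic(R')$ is injective by the projection formula. Thus (\ref{identity}) holds on $R$. The last assertion follows from the finiteness of $R\to\PP^n\times(\PP^1)^s$.
\cqfd

\begin{rema}\label{remden}{\rm Since $e_i^2=0$, the top self-intersection of an integral combination of the $e_i$ is divisible by $n!$. Hence, in any identity of the form (\ref{identity}), the coefficient of $H$ is divisible by every prime $\leq n$.}
\end{rema}

\section{Application to hypersurfaces over finite fields}\label{sec3}

From now on $n\geq3$. We fix $R$, $f_i$, $\lambda_i$ as in Theorem \ref{thpencils}, and put $e=e_1+\cdots+e_s$. We also fix elliptic curves $E_1,\ldots,E_s$ over $\overline\QQ$ with complex multiplication by pairwise distinct imaginary quadratic fields $K_1,\ldots,K_s$, and put $A=E_1\times\cdots\times E_s$.

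The construction depends on four integers: $m\in\{2,3\}$ and $t,r,q\geq1$. Let $u_i:E_i\to\PP^1$ be a Weierstrass coordinate of degree $m$, and let
$$
W=R\times_{(\PP^1)^s}A,
$$
with second projection $w:W\to A$. The scheme $W$ is finite and flat of degree $m^s$ over $R$. We do not need to know whether it is irreducible or reduced. Let $M$ be the pull-back of $H+te$ to $W$. It is an ample line bundle, and the pair $(W,M)$ depends only on $m$ and $t$.

Next choose $P_i\in\Pic^0(E_i)$ of order exactly $q$, and let $P=P_1\boxtimes\cdots\boxtimes P_s$. A trivialization of $P^{\otimes q}$ defines an \'etale covering of degree $q$
$$
\pi:Y={\rm Spec}_W\bigoplus_{j=0}^{q-1}w^*P^{\otimes(-j)}\longrightarrow W,
$$
on which $w^*P$ becomes trivial. Put $L=\pi^*M^{\otimes r}$. This step imitates the passage from a principal polarization to one of type $(1,\ldots,1,q)$ in the examples recalled in Section \ref{sec1}. We have
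\begin{equation}\label{volume}
L^n=q\,\nu,\qquad\hbox{where}\quad \nu=\nu(m,t,r)=m^s\,r^n\,(H+te)^n .
\end{equation}
Let $g_i:Y\to E_i$ be the components of $w\circ\pi$, and let $N_i=u_i^*\OO(r(\lambda_i+a_nt))$. By (\ref{identity}) and the definition of $Y$,
\begin{equation}\label{relations}
L^{\otimes a_n}\cong\bigotimes_{i=1}^sg_i^*N_i,\qquad
\bigotimes_{i=1}^sg_i^*P_i\cong\OO_Y .
\end{equation}
The pairs $(Y,L)$ lead to the following result.

\begin{theo}\label{thfinite}
There is an integer $c\geq2$, depending only on $n$, with the following property. Let $q$ and $d$ be positive integers such that $q$ divides $d$ and $d\geq cq$. Then, for infinitely many primes $\ell$, there is a non-zero form of degree $d$ in $n+2$ variables over $\FF_\ell$ which satisfies $(D_q)$.
\end{theo}

\noindent {\bf Proof.} The divisibility comes from the second relation in (\ref{relations}), through the following lemma.

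\begin{lemm}\label{lemnorm}
Let $B_1,\ldots,B_s$ be pairwise non-isogenous elliptic curves over an algebraically closed field, and let $Q_i\in\Pic^0(B_i)$ have order exactly $q$. Let $\Gamma$ be a smooth connected projective curve, with morphisms $h_i:\Gamma\to B_i$ such that $\bigotimes_ih_i^*Q_i$ is trivial. Then $q$ divides $\deg h_j$ for every $j$.
\end{lemm}

\noindent {\bf Proof.} A constant map has degree $0$, so assume that $h_j$ is finite, and let ${\rm Nm}:\Pic^0(\Gamma)\to\Pic^0(B_j)$ be its norm map. The homomorphism of elliptic curves
$$
{\rm Nm}\circ h_i^*:\Pic^0(B_i)\to\Pic^0(B_j)
$$
is zero for $i\neq j$, and is multiplication by $\deg h_j$ for $i=j$. Applying ${\rm Nm}$ to $\bigotimes_ih_i^*Q_i$, we see that $Q_j^{\otimes\deg h_j}$ is trivial.
\cqfd

We now map $Y$ to $\PP^{n+1}$. It is essential that the bound on $r$ below does not involve $q$.

\begin{lemm}\label{lemproj}
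There is an integer $r_0=r_0(m,t)$ such that, for all $r\geq r_0$ and all $q$, there exists a finite morphism $\phi:Y\to\PP^{n+1}$ with $\phi^*\OO(1)\cong L$, for which the set
$$
\Sigma=\{(y_0,\ldots,y_n)\in Y^{n+1}\ :\ y_i\neq y_j\hbox{ for }i\neq j,\ \ \phi(y_0)=\cdots=\phi(y_n)\}
$$
is finite.
\end{lemm}

\noindent {\bf Proof.} Let $\Theta$ be an exterior product of line bundles of degree $2$ on the $E_i$. For every $j$, the bundle $\Theta\otimes P^{\otimes(-j)}$ is again such a product, so it is generated by its sections. Choose $r_1\geq 1$ such that $M^{\otimes r}\otimes w^*\Theta^{-1}$ is generated by its sections for all $r\geq r_1$, and choose $r_2\geq 1$ such that $M^{\otimes r_2}$ is very ample. Neither choice depends on $q$. We put $r_0=r_1+nr_2$.

For $r'\geq r_1$, the vector bundle
$$
\pi_*\pi^*M^{\otimes r'}=\bigoplus_{j=0}^{q-1}M^{\otimes r'}\otimes w^*P^{\otimes(-j)}
$$
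is generated by its sections. Hence, for any closed point $y\in Y$, some section of $\pi^*M^{\otimes r'}$ is non-zero at $y$ and vanishes at all the other points of $\pi^{-1}(\pi(y))$.

Let $r\geq r_0$, and let $y_0,\ldots,y_n$ be distinct closed points of $Y$. Take a section $\sigma$ as above, with $y=y_0$ and $r'=r-nr_2$. For $1\leq i\leq n$, take a section $\tau_i$ of $M^{\otimes r_2}$ which is non-zero at $\pi(y_0)$, and which vanishes at $\pi(y_i)$ if $\pi(y_i)\neq\pi(y_0)$. Then $\sigma\cdot\pi^*(\tau_1\cdots\tau_n)$ is a section of $L$ vanishing at $y_1,\ldots,y_n$ but not at $y_0$. By symmetry, the evaluation map
\begin{equation}\label{eval}
H^0(Y,L)\longrightarrow\bigoplus_{i=0}^nL_{\mid y_i}
\end{equation}
is surjective.

Let $V=H^0(Y,L)^{n+2}$. Since $L$ is generated by its sections and $\dim Y=n$, a general element $(\sigma_0,\ldots,\sigma_{n+1})$ of $V$ has no common zero. It defines a morphism $\phi$, which is finite because $L$ is ample.

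Consider the set $I$ of pairs formed by an element of $V$ and an $(n+1)$-tuple of distinct points of $Y$, such that the matrix $(\sigma_j(y_i))$ has rank at most $1$. Matrices of rank at most $1$ have codimension $n(n+1)$ among matrices of size $(n+1)\times(n+2)$. By the surjectivity of (\ref{eval}),
$$
\dim I\leq \dim Y^{n+1}+\dim V-n(n+1)=\dim V .
$$
So the general fiber of $I\to V$ is finite. This fiber is $\Sigma$.
\cqfd

\begin{lemm}\label{lemred}
Let $r\geq r_0(m,t)$ and $q\geq1$. There is a number field $K$ such that, for all but finitely many primes $\ell$ which split completely in $K$, some non-zero form of degree $q\,\nu(m,t,r)$ over $\FF_\ell$ satisfies $(D_q)$.
\end{lemm}

\noindent {\bf Proof.} Take $\phi$ as in Lemma \ref{lemproj}. Choose a number field $K$ containing all the $K_i$, over which $Y$, $L$, $\phi$, the $E_i$, $g_i$, $N_i$, $P_i$ and the isomorphisms (\ref{relations}) are defined. These data extend over a dense open subset $U$ of ${\rm Spec}\,\OO_K[1/q]$. After shrinking $U$, we may assume that $Y$ is projective and flat over $U$, that the $E_i$ are elliptic curves over $U$, and that $\phi$ is finite.

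The locus $\Sigma$ extends to an open subscheme of the $(n+1)$-fold fiber product of $Y$ over $\PP^{n+1}_U$. It is of finite type over $U$ and its generic fiber is finite, so we may also assume that all its fibers are finite. Since $\phi_*\OO_Y$ is a coherent sheaf on $\PP^{n+1}_U$, the dimensions of its fibers are bounded by some integer $D$.

Let $\ell>D$ be a prime which splits completely in $K$ and lies below a point of $U$. The residue field of this point is $\FF_\ell$, and we denote reduction at this point by a bar. By flatness and (\ref{volume}), the direct image under $\bar\phi$ of the $n$-dimensional cycle of $\bar Y$ is an effective divisor of degree $q\nu$ in $\PP^{n+1}_{\FF_\ell}$. Let $F$ be its equation. We claim that $F$ satisfies $(D_q)$.

By a theorem of Deuring (\cite{lang}, Chapter 13, Theorem 12), an elliptic curve with complex multiplication by $K_i$ has ordinary reduction at a good place whose residue characteristic splits in $K_i$, and the geometric endomorphism algebra of the reduction is then $K_i$. So the curves $\bar E_i$ are pairwise non-isogenous over $\overline\FF_\ell$. As $\ell$ does not divide $q$, the bundles $\bar P_i$ still have order exactly $q$.

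We now work over $\overline\FF_\ell$. Let $C$ be an integral curve on which $F$ vanishes. It lies in $\bar\phi(\bar Y)$, so it is the image of an integral curve $C'\subset\bar Y$. Let $\delta$ be the degree of $C'\to C$. We have $\delta\leq D<\ell$, so this map is separable, and a general point of $C$ has $\delta$ distinct preimages in $C'$. As $\bar\Sigma$ is finite, it follows that $\delta\leq n$.

Let $\Gamma$ be the normalization of $C'$, and let $h_i:\Gamma\to\bar E_i$ be induced by $\bar g_i$. By the second relation in (\ref{relations}) and Lemma \ref{lemnorm}, $q$ divides each $\deg h_i$. By the first relation,
$$
a_n\,\delta\,\deg C=a_n\deg\bar L_{\mid\Gamma}=\sum_{i=1}^s\deg N_i\cdot\deg h_i\equiv0\pmod q .
$$
Since $\delta$ divides $n!$, we conclude that $q$ divides $b_n\deg C$.
\cqfd

We can now finish the proof of Theorem \ref{thfinite}. The positive integers $\nu(m,t,r)$ with $r\geq r_0(m,t)$ have no common prime factor. Indeed, given a prime $p$, take $m\in\{2,3\}$ different from $p$, then $t=p$, and then $r\geq r_0(m,p)$ prime to $p$. As
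$$
(H+pe)^n\equiv H^n=1\pmod p,
$$
formula (\ref{volume}) shows that $\nu(m,p,r)$ is prime to $p$.

We may therefore select finitely many of these integers, say $\nu_1,\ldots,\nu_k$, with greatest common divisor $1$. Let $c\geq 2$ be such that every integer $\geq c$ is a combination of the $\nu_j$ with non-negative integral coefficients. None of these choices involves $q$.

Given $q$ and $d$ as in the theorem, write $d/q=\sum_j\mu_j\nu_j$ with $\mu_j\geq0$. Lemma \ref{lemred} attaches a number field to $q$ and to each $\nu_j$, and infinitely many primes $\ell$ split completely in the compositum of these $k$ fields. For all but finitely many such $\ell$, we obtain forms $F_j$ over $\FF_\ell$, of degrees $q\nu_j$, which satisfy $(D_q)$. The form $\prod_jF_j^{\mu_j}$ has degree $d$ and satisfies $(D_q)$.
\cqfd

\section{Application to hypersurfaces over $\QQ$}\label{sec4}

Let $c$ be the constant of Theorem \ref{thfinite}. We say that an integer $d\geq 2$ is {\it admissible} if every prime power dividing $d$ is at most $d/c$. An integer $d\geq 2$ which is not admissible is the product of a prime power and of an integer smaller than $c$. There are $O(x/\log x)$ prime powers up to $x$, hence only $O(x/\log x)$ non-admissible integers up to $x$.

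As in \cite{paulsen}, we treat the different prime factors of $d$ at different primes of bad reduction.

\begin{theo}\label{thQ}
Let $n\geq3$ and let $d$ be admissible. There exists a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$, defined over $\QQ$, such that every subvariety of positive dimension of $X_\CC$ has degree divisible by $d/\gcd(d,b_n)$. In particular, if $d$ is prime to $n!$, all these degrees are divisible by $d$.

More precisely, there are an integer $N\geq 1$ and an integral form $F_0$ of degree $d$ such that this divisibility holds on the hypersurface $F=0$ for every integral form $F$ of degree $d$ congruent to $F_0$ modulo $N$.
\end{theo}

\noindent {\bf Proof.} Write $d=q_1\cdots q_h$, where the $q_j$ are powers of distinct primes. Since $d\geq cq_j$, Theorem \ref{thfinite} provides distinct primes $\ell_1,\ldots,\ell_h$ and non-zero forms $G_j$ of degree $d$ over $\FF_{\ell_j}$ satisfying $(D_{q_j})$. Let $N=\ell_1\cdots\ell_h$. By the Chinese remainder theorem, there is an integral form $F_0$ of degree $d$ which reduces to $G_j$ modulo $\ell_j$ for every $j$.

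Let $F\equiv F_0$ modulo $N$, and let $Z$ be a complex subvariety of positive dimension on which $F$ vanishes. By Lemma \ref{lemspec}, every $q_j$ divides $b_n\deg Z$. Hence $d$ divides $b_n\deg Z$, that is, $d/\gcd(d,b_n)$ divides $\deg Z$. If $d$ is prime to $n!$, it is prime to $b_n$.

Finally, a congruence class is Zariski dense in the space of forms of degree $d$, so it contains forms with non-zero discriminant.
\cqfd

When integral forms of degree $d$ are ordered by height, a congruence class has positive density and the singular forms have density zero. So the conclusion holds for a positive proportion of the smooth ones.

\begin{rema}{\rm The same divisibility follows for a very general complex hypersurface of degree $d$. Indeed, consider the hypersurfaces containing a one-dimensional subscheme with a given Hilbert polynomial. They form a closed subset of the parameter space. If the degree of the subscheme is not a multiple of $d/\gcd(d,b_n)$, this subset does not contain $X$.}
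\end{rema}

\begin{rema}{\rm Projective space may be replaced by any smooth projective variety $V$ of dimension $n+1$ over a number field $K$, with a very ample line bundle $\mathcal H$. Choose a finite $K$-morphism $\rho:V\to\PP^{n+1}$ with $\rho^*\OO(1)=\mathcal H$. By Bertini's theorem and the Zariski density used above, we can choose $X$ in Theorem \ref{thQ} so that $\rho^{-1}(X)$ is smooth. This is a member of $|d\mathcal H|$ defined over $K$. For any curve $C$ on it, $\mathcal H\cdot C=\deg\rho_*C$ is divisible by $d/\gcd(d,b_n)$.}
\end{rema}

\section{Consequences for the integral Hodge and Tate conjectures}\label{sec5}

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d$ over $\QQ$, and let $n/2<k<n$. By the Lefschetz hyperplane theorem and Poincar\'e duality, the degree identifies $H^{2k}(X_\CC,\ZZ)$ with $\ZZ$. All its elements are Hodge classes, since a linear section has degree $d\neq0$. We denote by $Z^{2k}(X)$ the quotient of this group by the classes of algebraic cycles. It is cyclic, and its order is the greatest common divisor of the degrees of the subvarieties of codimension $k$. This order divides $d$.

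In the same way, for every prime $p$, the degree identifies $H^{2k}_{\text{\'et}}(X_{\overline\QQ},\ZZ_p(k))$ with $\ZZ_p$, with trivial Galois action. The same degrees of cycles occur over $\overline\QQ$ as over $\CC$, so the cokernel of the $p$-adic cycle map over $\overline\QQ$ is $Z^{2k}(X)\otimes\ZZ_p$. Thus $Z^{2k}(X)$ measures the failure of both the integral Hodge conjecture and the integral Tate conjecture.

\begin{theo}\label{thhodge}
1) If $d$ is admissible and prime to $n!$, there is a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ over $\QQ$ such that $Z^{2k}(X)\cong\ZZ/d\ZZ$ for all $n/2<k<n$.

2) If $d\geq b_nc^2$ and $d/\gcd(d,b_n)$ is not a prime number, there is a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ over $\QQ$ such that $Z^{2k}(X)\neq0$ for all $n/2<k<n$.
\end{theo}

\noindent {\bf Proof.} The first statement follows from Theorem \ref{thQ}. For the second, let $g=\gcd(d,b_n)$. The integer $d'=d/g$ is at least $c^2$ and is composite, so it has a prime factor $p\leq\sqrt{d'}$. Put $q=gp$. Then $q$ divides $d$, and
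$$
d/q=d'/p\geq\sqrt{d'}\geq c .
$$
Theorem \ref{thfinite} gives a form of degree $d$ over some $\FF_\ell$ which satisfies $(D_q)$. Lift it to an integral form defining a smooth hypersurface $X$. By Lemma \ref{lemspec}, the degree of every subvariety of positive dimension of $X_\CC$ is divisible by $q/\gcd(q,b_n)$. Since $g\mid q\mid d$, we have $\gcd(q,b_n)=g$. So $p$ divides the order of $Z^{2k}(X)$.
\cqfd

For threefolds in $\PP^4$, the two conjectures therefore fail over $\QQ$ in every sufficiently large degree, except perhaps when $d$ is the product of a prime and a divisor of $72$. We do not know whether there is a smooth threefold in $\PP^4$ of prime degree $d$, defined over a number field, on which every curve has degree divisible by $d$.

\end{document}
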